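\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,esint}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Free boundaries for elliptic systems]{Regularity theory of free boundaries for elliptic systems and $\e$-scale flatness}
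\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study minimizers of the Alt--Caffarelli functional for a symmetric elliptic system whose coefficients oscillate periodically at scale $\e$. The components may be coupled arbitrarily, so there is no maximum principle. We prove that minimizers are Lipschitz uniformly in $\e$, and that an optimal domain which is close in measure to a half-space at one scale is $\e$-scale flat, with a power modulus, at all smaller scales. Thus the hypothesis of Zhuge's large-scale boundary regularity theory becomes a conclusion. For constant coefficients, including those of linear elasticity, the free boundary is analytic near every flat point. The proof uses only energy comparisons and works in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
The subject of this paper is the regularity of a domain that is selected by an elliptic system rather than prescribed. Let $A^\e(x)=A(x/\e)$ and $Q^\e(x)=Q(x/\e)$, with $A$ and $Q$ periodic. We consider $\R^m$-valued minimizers of
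\begin{equation}\label{eq.J}
J_\e(u;O)=\int_O\big(A^\e\nabla u\cdot\nabla u+Q^\e\,\one_{\{u\ne0\}}\big),\qquad O\subset\R^d .
\end{equation}
Formally, a minimizer $u$ and the region $D$ that it occupies solve the Bernoulli problem
\begin{equation*}
\left\{\begin{aligned}
&\nabla\cdot(A^\e\nabla u)=0 &&\text{in } D,\\
&u=0,\quad A^\e\nabla u\cdot\nabla u=Q^\e &&\text{on }\partial D .
\end{aligned}\right.
\end{equation*}
For $m=d$ this describes the optimal shape of a clamped elastic composite whose material costs $Q^\e$ per unit volume.

In a given domain, boundary regularity for such systems is well understood. Avellaneda and Lin \cite{AL87} proved the uniform Lipschitz estimate in $C^{1,\alpha}$ domains. Kenig and Prange \cite{KP15,KP18} allowed the boundary to oscillate at scale $\e$, and Zhuge \cite{Zh} showed that the large-scale estimate needs no boundary regularity at all below that scale. We use the following local form of his hypothesis.

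\begin{definition}\label{def.flat}
An open set $D$ is \emph{$\e$-scale flat in $B_{r_0}$ with modulus $\zeta$} if, for all $y\in\partial D\cap B_{r_0}$ and $r\in(\e,r_0)$, there is a unit vector $n$ such that
\begin{equation*}
B_r(y)\cap\{(x-y)\cdot n<-r\zeta(r,\e/r)\}\subset D\cap B_r(y)\subset\{(x-y)\cdot n<r\zeta(r,\e/r)\}.
\end{equation*}
\end{definition}

The model modulus in \cite{Zh} is $\zeta(r,s)=C(r^\alpha+s^\alpha)$. For later work on fluids, random coefficients and maximal functions, see \cite{HPZ,BFJR,SZ}. In all of these papers information passes from the domain to the solution.

The opposite passage, from the solution to the domain, is the other half of boundary regularity theory. For the Laplacian it begins with the theorem of Alt and Caffarelli \cite{AC81} that flat free boundaries are smooth; see also \cite{KT99,DeS11,DS20}. For scalar equations in periodic media, large-scale versions are due to Feldman \cite{Fe} and to Abedin and Feldman \cite{AF}. The vectorial theory \cite{CSY18,KL18,MTV20,DT20} concerns the energy $|\nabla u|^2$, for which every component is harmonic and $|u|$ is subharmonic. These proofs rest on barriers, Harnack inequalities or monotonicity formulas, which are not available for a general system. In two dimensions there is also an approach by epiperimetric inequalities \cite{SV19}, extended to a fourth order problem in \cite{LN}; it relies on a monotonicity formula as well.

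Our purpose is to prove the Alt--Caffarelli theorem for arbitrary symmetric strongly elliptic systems, uniformly in homogenization. To the best of our knowledge, the result is new even for the Lam\'e system with constant coefficients.

\subsection{Assumptions and main results}
Let $d\ge2$ and $m\ge1$. We regard $A(y)$ as a linear map on $\R^{m\times d}$ and assume:
\begin{itemize}
\item Ellipticity: $A(y)$ is symmetric and $\Lambda^{-1}|\xi|^2\le A(y)\xi\cdot\xi\le\Lambda|\xi|^2$ for all $\xi\in\R^{m\times d}$.
\item Periodicity: $A$ and $Q$ are $\Z^d$-periodic.
\item Regularity: $|A(y)-A(y')|\le\Lambda|y-y'|^\lambda$ for some $\lambda\in(0,1)$. The function $Q$ is only measurable, with $\Lambda^{-1}\le Q\le\Lambda$ and (as a normalization) mean value one.
\end{itemize}
A \emph{minimizer in $B_2$} is a function $u\in H^1(B_2;\R^m)$ with $J_\e(u;B_2)\le J_\e(v;B_2)$ whenever $v-u\in H^1_0(B_2;\R^m)$. The direct method gives one for all boundary values in $H^1$. Its \emph{optimal domain} $D$ is the interior of $\supp u$, and its \emph{free boundary} is $\partial D\cap B_2$.

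\begin{theorem}\label{thm.Lip}
Let $\e>0$ and let $u$ be a minimizer in $B_2$. Then $u$ is locally Lipschitz, and
\begin{equation}\label{est.Lip}
\|\nabla u\|_{L^\infty(B_{3/2})}\le C\big(1+\|\nabla u\|_{L^2(B_2)}\big),
\end{equation}
\begin{equation}\label{est.nondeg}
\Big(\fint_{B_r(x)}|u|^2\Big)^{1/2}\ge cr\qquad\text{if } x\in\supp u \text{ and } B_r(x)\subset B_2,
\end{equation}
where $C,c>0$ depend only on $d,m,\Lambda,\lambda$. Moreover, $u\neq0$ a.e.\ in $D$, $\nabla\cdot(A^\e\nabla u)=0$ in $D$, and $u=0$ on the free boundary.
\end{theorem}

Let $\hA$ be the homogenized tensor. Denote by $\cH$ the set of \emph{half-space solutions}
\begin{equation*}
U(x)=q\,(x\cdot\nu)^+,\qquad |\nu|=1,\quad \hA(q\otimes\nu)\cdot(q\otimes\nu)=1 .
\end{equation*}
The following is our main theorem.

\begin{theorem}\label{thm.main}
There is $\alpha=\alpha(d,\Lambda)\in(0,1)$, and for every $M\ge1$ there are $\delta,r_0,C>0$ depending only on $d,m,\Lambda,\lambda,M$, with the following property. Let $0<\e\le\delta$ and let $u$ be a minimizer in $B_2$ with $\|\nabla u\|_{L^2(B_2)}\le M$ and $0\in\partial D$. Suppose that for some unit vector $n$,
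\begin{equation}\label{hyp.flat}
\big|B_1\cap\big(D\,\triangle\,\{x\cdot n<0\}\big)\big|\le\delta .
\end{equation}
Then $D$ is $\e$-scale flat in $B_{r_0}$ with modulus $\zeta(r,s)=C(r^\alpha+s^\alpha)$. Furthermore, for all $y\in\partial D\cap B_{r_0}$ and $r\in(\e,r_0)$ there is $U\in\cH$ with
\begin{equation}\label{est.main}
\sup_{B_r(y)}|u-U(\cdot-y)|\le r\,\zeta(r,\e/r).
\end{equation}
\end{theorem}

For constant coefficients there is no smallest scale. Call a free boundary point $y$ \emph{flat} if the sets $(D-y)/r_k$ converge locally in measure to a half-space with $0$ on its boundary, for some sequence $r_k\to0$.

\begin{theorem}\label{thm.const}
Suppose that $A$ is constant and $Q=1$. Near every flat point, the free boundary of a minimizer is a real analytic hypersurface, $D$ lies on one side of it, and $u$ is analytic up to it. In particular this holds near every point of the reduced boundary of $D$.
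\end{theorem}

\begin{remark}
The theorems cover anisotropic linear elasticity. If $m=d$ and $A\xi\cdot\xi\ge\kappa|\operatorname{sym}\xi|^2$, add to the integrand the null Lagrangian $\frac\kappa2\big((\operatorname{tr}\xi)^2-\operatorname{tr}(\xi^2)\big)$. This leaves the minimizers unchanged, and the new form is at least $\frac\kappa2|\xi|^2$.
\end{remark}

\begin{remark}
The modulus in Theorem \ref{thm.main} is $\sigma$-admissible in the sense of \cite{Zh} for every $\sigma>0$. So optimal domains satisfy, near their flat points, the hypothesis of the large-scale Lipschitz estimate of \cite{Zh} for any periodic system.
\end{remark}

\begin{remark}
We do not estimate the size of the set of non-flat points. For the energy $|\nabla u|^2$ the optimal domain has locally finite perimeter \cite{MTV20}, but the proof uses the diagonal structure. For a general system we do not know whether this is true, or whether flat points always exist.
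\end{remark}

\subsection{Outline of the proof}
Write $|\xi|_a^2=a\xi\cdot\xi$ for a constant tensor $a$. If $|\xi|_a=1$ and $O\supset\{v\ne0\}$, then $\nabla v=0$ a.e.\ outside $O$, and so
\begin{equation}\label{eq.calib}
|\nabla v|_a^2+\one_O-2a\xi\cdot\nabla v=|\nabla v-\xi\one_O|_a^2\qquad\text{a.e.}
\end{equation}
The integral of $a\xi\cdot\nabla v$ depends only on the boundary values of $v$. Hence a minimizer of the constant-coefficient functional also minimizes the \emph{excess} $\int|\nabla v-\xi\one_{\{v\ne0\}}|_a^2$. This calibration is familiar for the Laplacian. It holds for every system, and it takes the place of the maximum principle in our proof.

The key step is a rigidity estimate (Lemma \ref{lem.geom}). A function close to $q\,x_d^+$ with excess $E$ can be written as $q\,(x_d-f)^++z$, where $\nabla f$ and $\nabla z$ have size $E^{1/2}$ in $L^2$. Moreover, its support differs from $\{x_d>f\}$ by a set of measure $O(E)$, not merely $O(E^{1/2})$. We can therefore glue competitors by interpolating $f$ and $z$ linearly. After blow-up we obtain a linear system with a natural boundary condition in the direction of $q$ and Dirichlet conditions for the other components. Its smoothness gives decay of the excess. The oscillations of $A^\e$ and $Q^\e$ contribute an algebraic error at each scale, by a quantitative form of $\Gamma$-convergence.

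The scheme of Lipschitz approximation followed by blow-up is that of De Giorgi and Almgren for minimal surfaces, and is close to Evans' partial regularity proof \cite{Ev86}. We also recall that Andersson and Weiss have announced a variational linearization of the scalar two-phase problem. The iteration with a homogenization error follows \cite{ASm16,Zh}. The proof of \eqref{est.Lip} adapts the dichotomy between small and large slopes used in \cite{DS20,Fe}.

Constants $C,c$ may change from line to line. They depend on $d,m,\Lambda,\lambda$ and, from Section 3 on, on a Lipschitz bound $K$. They never depend on $\e$.

\subsection{Organization of the paper}
Section 2 proves Theorem \ref{thm.Lip}. Section 3 compares $J_\e$ with the homogenized functional. Theorem \ref{thm.main} is proved in Section 4, and Theorem \ref{thm.const} in Section 5.

\section{Lipschitz Estimate}

\subsection{Correctors}
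For $\xi\in\R^{m\times d}$, let $\phi_\xi$ be the periodic solution of $\nabla\cdot A(\xi+\nabla\phi_\xi)=0$ with mean zero. Put $\Xi_\xi(x)=\xi+(\nabla\phi_\xi)(x/\e)$. By Schauder theory,
\begin{equation}\label{est.corr}
\|\phi_\xi\|_{L^\infty}+\|\nabla\phi_\xi\|_{L^\infty}\le C|\xi| .
\end{equation}
The mean values of $A^\e\Xi_\xi$ and $A^\e\Xi_\xi\cdot\Xi_\xi$ are $\hA\xi$ and $\hA\xi\cdot\xi$. The tensor $\hA$ is symmetric and has the same ellipticity bounds as $A$.

In this section balls have a common center $x$, and $\|F\|_r=(\fint_{B_r}|F|^2)^{1/2}$. We use the large-scale $C^{1,1/2}$ estimate of Avellaneda and Lin \cite{AL87}, in the form given in \cite[Theorem 1]{GNO20}.

\begin{lemma}\label{lem.AL}
There is $N_0=N_0(d,m,\Lambda)$ such that, for $N_0\e\le\rho\le r$, one has $|\xi|\le C\|\Xi_\xi\|_\rho$, and every solution of $\nabla\cdot(A^\e\nabla v)=0$ in $B_r$ satisfies
\begin{equation*}
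\inf_\xi\|\nabla v-\Xi_\xi\|_\rho\le C(\rho/r)^{1/2}\inf_\xi\|\nabla v-\Xi_\xi\|_r .
\end{equation*}
\end{lemma}

\subsection{The gradient bound}
The first lemma shows that a function with a large slope has a small zero set, even though $\Xi_\xi$ may vanish.

\begin{lemma}\label{lem.zero}
If $u\in H^1(B_r;\R^m)$ and $\xi\neq0$, then
\begin{equation*}
\frac{|B_r\cap\{u=0\}|}{|B_r|}\le C\bigg(\frac{\|\nabla u-\Xi_\xi\|_r^2}{|\xi|^2}+\frac\e r\bigg).
\end{equation*}
\end{lemma}

\begin{proof}
Choose an entry with $|\xi^j_i|\ge c|\xi|$, and let $g=\operatorname{sgn}(\xi_i^j)\,(u^j-\e\phi^j_\xi(\cdot/\e))$. Then $\partial_ig\ge c|\xi|-|\nabla u-\Xi_\xi|$. By \eqref{est.corr}, the zero set of $u$ lies in $S=B_r\cap\{|g|\le b\}$, where $b=C\e|\xi|$. On almost every line parallel to $e_i$ we have $\int\one_S\,\partial_ig\le2b$, because the integrand is the derivative of a truncation of $g$. Hence
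\begin{equation*}
c|\xi||S|\le Cbr^{d-1}+|S|^{1/2}|B_r|^{1/2}\|\nabla u-\Xi_\xi\|_r ,
\end{equation*}
and Young's inequality gives the claim.
\end{proof}

\begin{proof}[Proof of \eqref{est.Lip}]
Fix $x\in B_{3/2}$ and let $\Phi(r)=\|\nabla u\|_r$. We treat two ranges of radii together. In the upper range $N_0\e\le r\le1/2$, set $\omega(r)=(\e/r)^{1/2}$. In the lower range $r\le\min\{\e,1/2\}$, set $\omega(r)=(r/\e)^\lambda$ and let $\Xi_\xi$ stand for $\xi$ itself. Put $X(r)=\min_\xi\|\nabla u-\Xi_\xi\|_r$, and let $p(r)$ be the norm of a minimizing $\xi$. Then $\Phi\simeq X+p$.

Let $v$ solve $\nabla\cdot(A^\e\nabla v)=0$ in $B_r$ with $v=u$ on $\partial B_r$. Minimality and the symmetry of $A$ give
\begin{equation*}
\int_{B_r}A^\e\nabla(u-v)\cdot\nabla(u-v)\le\Lambda|B_r\cap\{u=0\}| .
\end{equation*}
In the upper range we estimate the right side by Lemma \ref{lem.zero}. In the lower range we use that $|\nabla u-\xi|=|\xi|$ a.e.\ on $\{u=0\}$. In both cases
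\begin{equation*}
\|\nabla(u-v)\|_r\le C\min\{1,X/p+\omega\}\le C(X/\Phi+\omega).
\end{equation*}
Now apply Lemma \ref{lem.AL} to $v$ in the upper range, and freeze the coefficients in the lower range. For a small fixed $\theta$, and $r,\theta r$ in the same range, we obtain
\begin{equation}\label{est.X}
X(\theta r)\le\Big(\frac14+\frac{C_0}{\Phi(r)}\Big)X(r)+C\omega(r)\big(1+\Phi(r)\big),\qquad |p(\theta r)-p(r)|\le CX(r).
\end{equation}

Let $r_l=\theta^lR$, where $R$ is the top of the range, and write $X_l=X(r_l)$, and so on. Put $L=4C_0+1$. Suppose that $\Phi_l>L$ for $i\le l\le j$. Then $X_{l+1}\le\frac12X_l+C\omega_l\Phi_l$ for $i\le l<j$. Summing this, and using the second inequality in \eqref{est.X}, we find
\begin{equation*}
\Phi_j\le C\Big(\Phi_i+\sum_{l=i}^{j}X_l\Big)\le C\Phi_i+C\sum_{l=i}^{j-1}\omega_l\Phi_l .
\end{equation*}
The same holds with any smaller index $\ge i$ in place of $j$. Since $\sum\omega_l\le C$, Gronwall's inequality gives $\Phi_j\le C\Phi_i$. If $i$ is chosen minimal, then either $i=0$ or $\Phi_i\le C\Phi_{i-1}\le CL$. Thus $\Phi\le C(1+\Phi(R))$ throughout each range.

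The radii in $(0,1/2]$ that belong to neither range lie in an interval whose endpoints have bounded ratio. Hence $\Phi(r)\le C(1+\Phi(1/2))$ for all $r\le1/2$, and \eqref{est.Lip} follows. By rescaling, $u$ is locally Lipschitz in $B_2$.
\end{proof}

\subsection{Nondegeneracy}
We now complete the proof of Theorem \ref{thm.Lip}. Let $\rho<r$, and compare $u$ with $(1-\eta)u$, where $\eta\in C_0^\infty(B_r)$ equals one on $B_\rho$. This gives
\begin{equation*}
J_\e(u;B_\rho)\le CJ_\e(u;B_r\setminus B_\rho)+\frac C{(r-\rho)^2}\int_{B_r}|u|^2 .
\end{equation*}
Widman's hole filling and the usual iteration over $\rho$ yield
\begin{equation}\label{est.Cacc}
J_\e(u;B_{r/2})\le\frac C{r^2}\int_{B_r}|u|^2 .
\end{equation}

Put $\Theta(x,r)=r^{-d}J_\e(u;B_r(x))$. If $\Theta(x,r)\le c_1$ with $c_1$ small, then $u$ vanishes on half of $B_r$. The Sobolev--Poincar\'e inequality with exponent $2d/(d+2)$ and H\"older's inequality then give
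\begin{equation*}
\int_{B_r}|u|^2\le C|B_r\cap\{u\ne0\}|^{2/d}\int_{B_r}|\nabla u|^2 .
\end{equation*}
By \eqref{est.Cacc}, $\Theta(x,r/2)\le C\Theta(x,r)^{1+2/d}\le\frac12\Theta(x,r)$. Iterating, we see that $\{u\ne0\}$ has density zero at $x$.

If $\fint_{B_r(x)}|u|^2<c^2r^2$ with $c$ small, then \eqref{est.Cacc} gives $\Theta(y,r/4)\le c_1$ for all $y\in B_{r/4}(x)$. So $u=0$ in $B_{r/4}(x)$, and $x\notin\supp u$. This proves \eqref{est.nondeg}.

By \eqref{est.nondeg} and the local Lipschitz bound, no point of $\supp u$ is a density point of $\{u=0\}$. Hence $u\neq0$ a.e.\ in $D$. A perturbation supported in $D$ therefore cannot increase the second term of $J_\e$, and so $u$ solves the system in $D$. Finally, a free boundary point is a limit of points outside $\supp u$, so $u$ vanishes there. \qed

\section{Approximation by the Homogenized Functional}

Define
\begin{equation*}
J_0(v;O)=\int_O\big(\hA\nabla v\cdot\nabla v+\one_{\{v\ne0\}}\big).
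\end{equation*}
In this section $B$ is a ball of radius at most one and $K\ge1$. Lipschitz functions are extended to $\R^d$ with the same constant when necessary.

\subsection{Truncation}
Mollification enlarges the support, so we truncate first. For a system, truncation may increase the energy, and the level has to be chosen with care. Let $T_\tau(y)=\vartheta(|y|/\tau)y$ for $y\in\R^m$, where $\vartheta=0$ on $[0,2]$, $\vartheta=1$ on $[4,\infty)$, and $\vartheta$ is linear in between. This map is $3$-Lipschitz.

\begin{lemma}\label{lem.trunc}
There is $\gamma=\gamma(\Lambda)\in(0,1/4)$ with the following property. Let $(\mathcal A,\mathcal Q,J)$ be $(A^\e,Q^\e,J_\e)$ or $(\hA,1,J_0)$. If $v$ is $K$-Lipschitz and $0<t\le1/16$, there is $\tau\in[t,t^{1/2}]$ such that $w=T_\tau(v)$ satisfies
\begin{equation}\label{est.trunc}
\int_B\mathcal A\nabla w\cdot\nabla w+\int_{B\cap\{|v|>\tau\}}\mathcal Q\le J(v;B)+Ct^{2\gamma}.
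\end{equation}
\end{lemma}

\begin{proof}
Let $n$ be the largest integer with $4^nt\le t^{1/2}$, and put $\mu_j=J(v;B\cap\{|v|\le4^jt\})$. For $\tau=4^jt$, the left side of \eqref{est.trunc} is at most $J(v;B)+\omega_j$, where
\begin{equation*}
\omega_j=C_0(\mu_{j+1}-\mu_j)-\mu_j,\qquad C_0=9\Lambda^2 .
\end{equation*}
Let $\omega=\min_{0\le j<n}\omega_j$. We may assume $\omega>0$. Then $\mu_{j+1}+\omega\ge(1+C_0^{-1})(\mu_j+\omega)$ for $j<n$. Since $\mu_n\le C$, this gives $\omega\le C(1+C_0^{-1})^{-n}\le Ct^{2\gamma}$, with $2\gamma=\log(1+C_0^{-1})/\log16$.
\end{proof}

\subsection{Comparison of energies}

\begin{lemma}\label{lem.Gamma}
Let $v$ be $K$-Lipschitz and let $\e$ be small depending on $K$. There are $C$-Lipschitz functions $v_*$ and $v^*$ such that $|v_*-v|+|v^*-v|\le C\e^{1/4}$, $\{v_*\ne0\}\subset\{v\ne0\}$, and
\begin{equation*}
J_0(v_*;B)\le J_\e(v;B)+C\e^\gamma,\qquad J_\e(v^*;B)\le J_0(v;B)+C\e^\gamma .
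\end{equation*}
\end{lemma}

\begin{proof}
Put $\ell=\e^{1/2}$, and let $\rho_\ell\geq 0$ be a standard mollifier supported in $B_\ell$. If $b$ is bounded and periodic with mean zero and $g$ is Lipschitz, a decomposition into $\e$-cubes gives, for any ball $B'$ of radius $r$,
\begin{equation}\label{est.avg}
\Big|\int_{B'}b(x/\e)g\Big|\le C\e\|b\|_\infty\big(r^d\|\nabla g\|_\infty+r^{d-1}\|g\|_\infty\big).
\end{equation}

\emph{Step 1: the quadratic terms.} Let $w$ be any $3K$-Lipschitz function, and $w_\ell=\rho_\ell*w$. Fix $x$, and put $\xi=\nabla w_\ell(x)$ and $\varrho=\rho_\ell(x-\cdot)$. By convexity,
\begin{equation*}
\int\varrho\,A^\e\nabla w\cdot\nabla w\ge2\int\varrho\,A^\e\Xi_\xi\cdot\nabla w-\int\varrho\,A^\e\Xi_\xi\cdot\Xi_\xi .
\end{equation*}
By \eqref{est.avg}, the last integral is $\hA\xi\cdot\xi+O(\e/\ell)$. The field $F=A^\e\Xi_\xi-\hA\xi$ is divergence free and has mean zero, so
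\begin{equation*}
\int\varrho\,F\cdot\nabla w=-\int F\cdot\big((w-w(x))\otimes\nabla\varrho\big)=O(\e/\ell).
\end{equation*}
Therefore
\begin{equation}\label{est.lower}
\int_B\hA\nabla w_\ell\cdot\nabla w_\ell\le\int_BA^\e\nabla w\cdot\nabla w+C\e^{1/2}.
\end{equation}
Next let $w^\sharp(x)=w_\ell(x)+\e\phi_{\nabla w_\ell(x)}(x/\e)$. Since $|\nabla^2w_\ell|\le C/\ell$, we have $\nabla w^\sharp(x)=\Xi_{\nabla w_\ell(x)}(x)+O(\e/\ell)$. By \eqref{est.avg} and Jensen's inequality,
\begin{equation}\label{est.upper}
\int_BA^\e\nabla w^\sharp\cdot\nabla w^\sharp\le\int_B\hA\nabla w\cdot\nabla w+C\e^{1/2}.
\end{equation}

\emph{Step 2: the measure terms.} Let $t=2\sqrt dK\ell$ and $w=T_\tau(v)$ with $\tau\in[t,t^{1/2}]$. Both $w_\ell$ and $w^\sharp$ vanish outside $\supp w_\ell$, which lies within distance $\ell$ of $\{|v|\ge2\tau\}$. Hence $|v|>\tau$ on every $\e$-cube that meets $\supp w_\ell$. As $Q^\e$ has mean one on each such cube, the set $S=B\cap\supp w_\ell$ satisfies
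\begin{equation*}
|S|\le\int_{B\cap\{|v|>\tau\}}Q^\e+C\e,\qquad\int_SQ^\e\le|B\cap\{|v|>\tau\}|+C\e .
\end{equation*}
Also $|w_\ell-v|+|w^\sharp-v|\le C\e^{1/4}$.

Now take $v_*=w_\ell$, with $\tau$ given by Lemma \ref{lem.trunc} for $J_\e$. Take $v^*=w^\sharp$, with $\tau$ given by that lemma for $J_0$. The claims follow from \eqref{est.trunc}, \eqref{est.lower} and \eqref{est.upper}.
\end{proof}

\begin{corollary}\label{cor.comp}
Let $u$ be a minimizer in $B_2$ that is $K$-Lipschitz in $B_{3/2}$. For every ball $B\subset B_1$ and every $K$-Lipschitz function $v$,
\begin{equation*}
J_\e(u;B)\le J_0(v;B)+C\Big(\e^\gamma+\sup_{\partial B}|u-v|\Big).
\end{equation*}
\end{corollary}

\begin{proof}
We may assume that $\e$ is small. Let $\kappa=\e^{1/4}+\sup_{\partial B}|u-v|$ and $\eta=(1-\dist(\cdot,\partial B)/\kappa)^+$. On $\{\eta>0\}$ we have $|u-v^*|\le C\kappa$. So $v^*+\eta(u-v^*)$ is $C$-Lipschitz in $B$, equals $u$ on $\partial B$, and differs from $v^*$ on a set of measure at most $C\kappa$. Use it as a competitor.
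\end{proof}

\section{Flatness of the Free Boundary}

In the first two subsections we use the notation
\begin{equation*}
\be=(1,0,\dots,0)\in\R^m,\qquad\xi=\be\otimes e_d,\qquad B=B_{1/8},\qquad B^+=B\cap\{x_d>0\}.
\end{equation*}
We write $x=(x',x_d)$, and $B'_r$ for balls in $\R^{d-1}$.

\subsection{Boundary geometry}
The following rigidity estimate involves no equation.

\begin{lemma}\label{lem.geom}
Given $K$, there are $\tau_1>0$ and $C$ such that the following holds. Let $u$ be $K$-Lipschitz in $B_1$, and put $G=\nabla u-\xi\one_{\{u\ne0\}}$. Suppose that $E=\int_{B_1}|G|^2\le\tau_1$ and that, for some $\tau\le\tau_1$,
\begin{equation}\label{hyp.geom}
|u-x_d^+\be|\le\tau\ \text{ in }B_1,\qquad u=0\ \text{ in }B_{3/4}\cap\{x_d\le-\tau\}.
\end{equation}
Then there are $C$-Lipschitz functions $f:B\to\R$ and $z:B\to\R^m$ such that
\begin{equation*}
u=(x_d-f)^+\be+z,\qquad|f|\le C(\tau+E^{1/d})\qquad\text{in }B,
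\end{equation*}
and, with $P=B\cap\{x_d>f\}$ and $N=P\,\triangle\,(B\cap\{u\ne0\})$,
\begin{equation}\label{est.geom}
\int_B\big(|\nabla f|^2+|\nabla z|^2\big)+|N|\le CE .
\end{equation}
\end{lemma}

\begin{proof}
Let $\cC=B'_{1/2}\times(-\frac12,\frac12)$, $\cC_0=\frac12\cC$, $s=u^1$ and $g=|G|\one_\cC$. Almost everywhere in $\cC$,
\begin{equation}\label{est.sg}
|\nabla's|\le g,\qquad|\partial_ds-\one_{\{u\ne0\}}|\le g .
\end{equation}
Let $M'$ and $M_d$ be the uncentered Hardy--Littlewood maximal operators in $x'$ and in $x_d$, and set $g^*=M_d(g+M'g)$. For a small $\kappa=\kappa(d)$, let $\cR$ be the set of points of $\cC_0$ at which $g^*\le\kappa$ and which lie on a vertical line where \eqref{est.sg} holds a.e. Since $\|g^*\|_{L^2}^2\le CE$,
\begin{equation}\label{est.bad}
|\cC_0\setminus\cR|\le CE .
\end{equation}
Put $\cG=\cR\cap\{s>0\}$.

\emph{Step 1.} We claim that
\begin{equation}\label{est.cone}
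x_d-s(x)\le y_d-s(y)+\tfrac14|x-y|\qquad\text{for all }x\in\cR,\ y\in\cG .
\end{equation}
Let $\ell=|x-y|/4$ and $t_0=\max\{x_d,y_d\}$. The definition of $\cR$ provides $t\in(t_0,t_0+\ell)$ such that $M'g(x',t)+M'g(y',t)\le10\kappa$ and $|\nabla's|\le g$ a.e.\ on the horizontal slice at height $t$. The pointwise Poincar\'e inequality in that slice gives
\begin{equation*}
|s(x',t)-s(y',t)|\le C_d\,\kappa|x-y| .
\end{equation*}
Now move upward from $y$. As long as $s$ is positive, \eqref{est.sg} gives $\partial_ds\ge1-g$, and so $s(y+re_d)\ge s(y)+(1-\kappa)r$. Hence $s$ remains positive, and
\begin{equation*}
s(y',t)\ge s(y)+(1-\kappa)(t-y_d).
\end{equation*}
Above $x$ we only use $\partial_ds\le1+g$, which gives
\begin{equation*}
s(x)\ge s(x',t)-(1+\kappa)(t-x_d).
\end{equation*}
The last three displays imply \eqref{est.cone} if $\kappa$ is small.

\emph{Step 2.} Define the $\frac14$-Lipschitz function
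\begin{equation*}
f_0(x)=\inf_{y\in\cG}\big(y_d-s(y)+\tfrac14|x-y|\big).
\end{equation*}
By \eqref{est.cone}, $x_d-s\le f_0$ on $\cR$, with equality on $\cG$. Consequently
\begin{equation}\label{eq.RG}
\cR\cap\{x_d>f_0\}=\cG,\qquad|\nabla f_0|\le g\ \text{ a.e.\ on }\cG .
\end{equation}
With \eqref{est.bad}, this gives $\int_{\cC_0\cap\{x_d>f_0\}}|\nabla f_0|^2\le CE$.

By \eqref{hyp.geom}, $|y_d-s(y)|\le2\tau$ on $\cG$, and $\cG\supset\cR\cap\{x_d>\tau\}$. In view of \eqref{est.bad}, we get $|f_0|\le C(\tau+E^{1/d})$ on $\cC_0\cap\{x_d\ge0\}$. The set $\{x_d>f_0\}$ is the region above the graph of a $\frac13$-Lipschitz function $\Gamma(x')$, and $|\Gamma|\le C(\tau+E^{1/d})$ on $B'_{1/4}$.

Let $f=f_0$ above this graph, and $f(x)=f_0(x',2\Gamma(x')-x_d)$ below it. For small $\tau_1$, the reflections of points of $B$ lie in $\cC_0$. So $f$ satisfies the asserted bounds. Since $|\partial_df|\le\frac14$ and $f=x_d$ on the graph, $\{x_d>f\}=\{x_d>f_0\}$.

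\emph{Step 3.} Let $S=\cC\cap\{u\neq0,\ s\le0\}$. The function $\min\{s,0\}$ vanishes on the top and the bottom of $\cC$, and $\nabla s=0$ a.e.\ on $\{u=0\}$. Hence $\int_S\partial_ds=0$. By \eqref{est.sg}, $|S|\le\int_Sg\le|S|^{1/2}E^{1/2}$, that is, $|S|\le E$. By \eqref{eq.RG}, $N\subset S\cup(\cC_0\setminus\cR)$, so $|N|\le CE$. Finally, $z=u-(x_d-f)^+\be$ satisfies
\begin{equation}\label{eq.G}
G=\nabla z-\one_P\,\be\otimes\nabla f+(\one_P-\one_{\{u\ne0\}})\xi\qquad\text{a.e.\ in }B,
\end{equation}
which completes the proof of \eqref{est.geom}.
\end{proof}

For small $\tau_1$ the function $z$ vanishes on $B\cap\{x_d<-\frac1{16}\}$. Let $\bar f$ be the mean of $f$ on $B$. The Poincar\'e inequality and the Lipschitz bounds give
\begin{equation}\label{est.fz}
\|f-\bar f\|_{L^2(B)}+\|z\|_{L^2(B)}\le CE^{1/2},\qquad\|f-\bar f\|_{L^\infty(B)}+\|z\|_{L^\infty(B)}\le CE^{1/(d+2)} .
\end{equation}

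\subsection{Linearization}
Let $a_k\to a$ be constant symmetric tensors with uniform ellipticity bounds and $|\xi|_{a_k}=1$. Put $I_k(v)=\int_{B_1}(|\nabla v|^2_{a_k}+\one_{\{v\ne0\}})$.

\begin{lemma}\label{lem.blowup}
Let $h_k,\tau_k\to0^+$. Let $u_k$ be $K$-Lipschitz and satisfy \eqref{hyp.geom} with $\tau=\tau_k$. Put $G_k=\nabla u_k-\xi\one_{\{u_k\ne0\}}$, and assume that $\int_{B_1}|G_k|^2\le C_0h_k^2$. Assume also that
\begin{equation}\label{hyp.almost}
I_k(u_k)\le I_k(v_k)+o(h_k^2)
\end{equation}
for every uniformly Lipschitz sequence $v_k$ with $v_k=u_k$ on $\partial B_1$. Then there is $V\in H^1(B^+;\R^m)$ such that, along a subsequence,
\begin{equation*}
\one_{\{u_k\ne0\}}\to\one_{B^+}\ \text{ in }L^1(B),\qquad h_k^{-1}G_k\to\one_{B^+}\nabla V\ \text{ in }L^2_{\rm loc}(B).
\end{equation*}
Moreover, $|\nabla V|+|\nabla^2V|\le C$ in $B^+\cap B_{1/16}$, with $C$ depending only on $d,m,C_0$ and the ellipticity bounds, and
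\begin{equation}\label{eq.tangent}
\nabla V(0)=\be\otimes b+p\otimes e_d,\qquad a\xi\cdot\nabla V(0)=0
\end{equation}
for some $b\perp e_d$ and $p\in\R^m$.
\end{lemma}

\begin{proof}
\emph{Step 1: compactness.} Let $f_k,z_k,P_k,N_k$ be given by Lemma \ref{lem.geom}, and put $\psi_k=(f_k-\bar f_k)/h_k$ and $w_k=z_k/h_k$. Along a subsequence, $(\psi_k,w_k)\to(\psi,w)$ weakly in $H^1(B)$ and strongly in $L^2(B)$, and
\begin{equation*}
\big(|\nabla\psi_k|^2+|\nabla w_k|^2+h_k^{-2}\one_{N_k}\big)\,dx\rightharpoonup\mu
\end{equation*}
for a finite measure $\mu$ on $B$. Since $f_k\to0$ uniformly, $\one_{P_k}$ and $\one_{\{u_k\ne0\}}$ tend to $\one_{B^+}$ in $L^1(B)$, and $w=0$ in $B\cap\{x_d<0\}$.

Set $V=w-\psi\be$ in $B^+$. Then $V^j=0$ on $\{x_d=0\}$ for $j\ge2$. By \eqref{eq.G} and $|N_k|\le Ch_k^2$, we have $h_k^{-1}G_k\rightharpoonup\one_{B^+}\nabla V$ weakly in $L^2(B)$.

\emph{Step 2: gluing.} Fix $\rho<1/8$ with $\mu(\partial B_\rho)=0$. Let $\varphi\in C_0^\infty(B_\rho;\R^m)$ satisfy $\varphi^j=0$ on $\{x_d=0\}$ for $j\ge2$. We claim that
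\begin{equation}\label{est.limsup}
\limsup_{k\to\infty}h_k^{-2}\int_{B_\rho}|G_k|_{a_k}^2\le\int_{B_\rho\cap B^+}|\nabla(V+\varphi)|_a^2 .
\end{equation}
Write $V+\varphi=w'-\psi'\be$ in $B^+$, where $\psi'=\psi-\varphi^1$ and $w'=w+\one_{B^+}(\varphi-\varphi^1\be)$. Both functions are in $H^1(B)$, and $w'=0$ for $x_d<0$. So we can approximate $(\psi',w')$ in $H^1(B_\rho)$ by smooth pairs $(\tilde\psi,\tilde w)$ with $\tilde w=0$ near $\{x_d\le0\}$. Fix such a pair.

Let $\sigma$ be so small that $\varphi=0$ on $R=B_\rho\setminus B_{\rho-2\sigma}$. Take cutoff functions $\eta_1\in C_0^\infty(B_\rho)$ and $\eta_2\in C_0^\infty(B_{\rho-\sigma})$, equal to one on $B_{\rho-\sigma}$ and $B_{\rho-2\sigma}$ respectively, with gradients at most $C/\sigma$. Define
\begin{equation*}
\tilde f_k=\bar f_k+h_k\big(\eta_2\tilde\psi+(1-\eta_2)\psi_k\big),\qquad\tilde z_k=h_k\big(\eta_1\tilde w+(1-\eta_1)w_k\big).
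\end{equation*}
Let $v_k=(x_d-\tilde f_k)^+\be+\tilde z_k$ in $B_\rho$, and $v_k=u_k$ elsewhere. By \eqref{est.fz}, this sequence is uniformly Lipschitz.

Put $\tilde P_k=\{x_d>\tilde f_k\}$. For large $k$, $\tilde w$ vanishes outside $\tilde P_k$. Suppose that $v_k\neq0$ at a point of $B_\rho\setminus\tilde P_k$. At this point $(1-\eta_1)z_k\ne0$, hence $\eta_2=0$ and $\tilde f_k=f_k$. So the point lies in $R\setminus P_k$, and $u_k=z_k\neq0$ there. We conclude that
\begin{equation*}
B_\rho\cap\{v_k\neq0\}\subset O_k:=\tilde P_k\cup(N_k\cap R).
\end{equation*}
Since $\int_{B_\rho}a_k\xi\cdot\nabla(u_k-v_k)=0$, it follows from \eqref{hyp.almost} and \eqref{eq.calib} that
\begin{equation*}
\int_{B_\rho}|G_k|^2_{a_k}\le\int_{B_\rho}\big|\nabla\tilde z_k-\one_{\tilde P_k}\be\otimes\nabla\tilde f_k-\one_{O_k\setminus\tilde P_k}\xi\big|_{a_k}^2+o(h_k^2).
\end{equation*}
Split the last integral into $B_{\rho-2\sigma}$ and $R$, divide by $h_k^2$, and let $k\to\infty$. The left side of \eqref{est.limsup} is then at most
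\begin{equation*}
\begin{aligned}
&\int_{B_\rho\cap B^+}|\nabla(\tilde w-\tilde\psi\be)|_a^2+C\mu(\overline R)+C\int_R\big(|\nabla\tilde\psi|^2+|\nabla\tilde w|^2\big)\\
&\qquad+\frac C{\sigma^2}\int_R\big(|\tilde\psi-\psi|^2+|\tilde w-w|^2\big).
\end{aligned}
\end{equation*}
Now let $(\tilde\psi,\tilde w)\to(\psi',w')$. The last term tends to zero, since $(\psi',w')=(\psi,w)$ on $R$. Letting $\sigma\to0$ then gives \eqref{est.limsup}.

\emph{Step 3: the limit problem.} With $\varphi=0$, \eqref{est.limsup} upgrades the weak convergence of $h_k^{-1}G_k$ to strong convergence in $L^2(B_\rho)$. For general $\varphi$ it then says that $V$ minimizes $\int_{B^+}|\nabla V|_a^2$. Thus
\begin{equation*}
\int_{B^+}a\nabla V\cdot\nabla\varphi=0
\end{equation*}
for all $\varphi\in C_0^\infty(B;\R^m)$ whose components $\varphi^j$, $j\ge2$, vanish on $\{x_d=0\}$.

The form $a$ is positive definite, and this class of test functions is invariant under tangential translations. So difference quotients give local $H^1$ bounds for all tangential derivatives of $V$, and the system then controls the normal derivatives. Hence $V$ is smooth up to $\{x_d=0\}$, with the stated bound.

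The Dirichlet condition gives $\nabla'V^j(0)=0$ for $j\ge2$. The natural boundary condition for $V^1$ reads $a\nabla V\cdot(\be\otimes e_d)=0$ on $\{x_d=0\}$. Together these are \eqref{eq.tangent}.
\end{proof}

\subsection{Excess decay estimate}
Fix $K$. Let $\cM_\e$ be the class of minimizers of $J_\e$ in $B_2$ that are $K$-Lipschitz in $B_{3/2}$ and have $0\in\partial D$. If $u\in\cM_\e$ and $r\le1$, then $u(r\,\cdot)/r\in\cM_{\e/r}$. For $U=q(x\cdot\nu)^+\in\cH$, define
\begin{equation*}
\begin{aligned}
H(r;U)&=\frac1r\sup_{B_r}|u-U|,\\
\cE(r;U)&=\fint_{B_r}\big(A^\e\nabla u\cdot\nabla u+Q^\e\one_{\{u\ne0\}}-2\hA(q\otimes\nu)\cdot\nabla u\big).
\end{aligned}
\end{equation*}
For constant coefficients, $\cE$ is the mean excess, by \eqref{eq.calib}. In general it may be negative. Corollary \ref{cor.comp} with $v=U$, and the divergence theorem, give
\begin{equation}\label{est.start}
\cE(1;U)\le C\big(H(1;U)+\e^\gamma\big).
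\end{equation}
We write $|U-U'|=|q-q'|+|\nu-\nu'|$ and $\beta=2/(d+2)$.

\begin{lemma}\label{lem.decay}
There are $\theta\in(0,1/16)$, $\tau_0>0$ and $C$ with the following property. Let $u\in\cM_\e$ and $U\in\cH$, and put $h^2=\cE(1;U)^++\e^{\gamma/2}$. If $H(1;U)+h\le\tau_0$, then there is $U'\in\cH$ such that
\begin{equation}\label{est.decay}
|U-U'|\le Ch,\qquad\cE(\theta;U')\le\theta h^2,
\end{equation}
and $H(\theta;U')\le Ch^\beta$.
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to constant coefficients.} Let $\bar u=u_*$ be given by Lemma \ref{lem.Gamma} for the ball $B_1$. Then $|\bar u-u|\le C\e^{1/4}$, and $\e^{1/4}\le\e^\gamma\le h^4$. By Lemma \ref{lem.Gamma}, \eqref{eq.calib} and the divergence theorem,
\begin{equation}\label{est.ubar1}
\int_{B_1}\big|\nabla\bar u-(q\otimes\nu)\one_{\{\bar u\ne0\}}\big|^2_{\hA}\le|B_1|\,\cE(1;U)+C\e^\gamma\le Ch^2 .
\end{equation}
In the other direction, Corollary \ref{cor.comp} with $v=\bar u$ gives, for any $U'\in\cH$ and $\theta\le1$,
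\begin{equation}\label{est.ubar2}
|B_\theta|\,\cE(\theta;U')\le\int_{B_\theta}\big|\nabla\bar u-(q'\otimes\nu')\one_{\{\bar u\ne0\}}\big|^2_{\hA}+Ch^4 .
\end{equation}
If $v$ is $K'$-Lipschitz and $v=\bar u$ on $\partial B_1$, the same two results give
\begin{equation}\label{est.ubar3}
J_0(\bar u;B_1)\le J_\e(u;B_1)+C\e^\gamma\le J_0(v;B_1)+C(K')h^4 .
\end{equation}
By \eqref{est.nondeg}, $u$ vanishes in $B_{3/4}\cap\{x\cdot\nu<-CH(1;U)\}$, and hence so does $\bar u$.

Rotate $\R^d$ so that $\nu=e_d$, and apply a similarity of $\R^m$ so that $q=\be$. We apply these changes to $\bar u$ and $\hA$; they alter all constants by bounded factors. Then $\bar u$ satisfies \eqref{hyp.geom} with $\tau=C(H(1;U)+\e^{1/4})$.

\emph{Step 2: the height.} By \eqref{est.ubar1} and \eqref{est.fz}, we have $|u-q(x\cdot\nu-\bar f)^+|\le Ch^\beta$ in $B_{1/8}$, where $|\bar f|<1/8$. Since $u(0)=0$, we get $\bar f\ge-Ch^\beta$. If $\bar f>0$, then $|u|\le Ch^\beta$ in the ball of radius $\bar f$, and \eqref{est.nondeg} gives $\bar f\le Ch^\beta$. Hence $H(1/8;U)\le Ch^\beta$. The bound for $H(\theta;U')$ will therefore follow from \eqref{est.decay}.

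\emph{Step 3: the excess.} Consider any sequence of coefficients, parameters $\e_k$, minimizers $u_k$ and half-space solutions $U_k$ for which $H(1;U_k)+h_k\to0$. In the coordinates of Step 1, a subsequence of the homogenized tensors $a_k$ converges to some $a$. By \eqref{est.ubar1} and \eqref{est.ubar3}, Lemma \ref{lem.blowup} applies to $\bar u_k$.

Let $b$ and $p$ be as in \eqref{eq.tangent}. Then
\begin{equation*}
(\be+h_kp)\otimes(e_d+h_kb)=\xi+h_k\nabla V(0)+O(h_k^2),
\end{equation*}
and this rank-one matrix has $a_k$-norm $1+o(h_k)$, because $a\xi\cdot\nabla V(0)=0$. Normalizing its two factors, we obtain half-space solutions $U_k'$ with $|U_k-U'_k|\le C_1h_k$ and
\begin{equation*}
q_k'\otimes\nu_k'=\xi+h_k\nabla V(0)+o(h_k).
\end{equation*}
By \eqref{est.ubar2} and the strong convergence in Lemma \ref{lem.blowup}, for every $\theta<1/16$,
\begin{equation*}
\limsup_{k\to\infty}\frac{\cE(\theta;U'_k)}{h_k^2}\le\frac1{|B_\theta|}\int_{B_\theta\cap B^+}|\nabla V-\nabla V(0)|_a^2\le C_1\theta^2 .
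\end{equation*}
Here $C_1\geq 1$ is independent of $\theta$ and of the sequence. Fix $\theta=1/(32C_1)$. If \eqref{est.decay}, with $C=C_1$, failed for every $\tau_0$, a sequence of counterexamples would contradict what we have just shown.
\end{proof}

\subsection{Iteration}
We first convert flatness in measure into closeness to a half-space solution.

\begin{lemma}\label{lem.initial}
Given $M$ and $\tau\in(0,1/4)$, there is $\delta\in(0,\tau^2)$ such that, under the hypotheses of Theorem \ref{thm.main}, $H(r;U)\le\tau$ for some $r\in(\sqrt\delta,1/4)$ and some $U\in\cH$.
\end{lemma}

\begin{proof}
Suppose not, and take counterexamples $u_k$ with $\delta_k\to0$ and coefficients $A_k,Q_k$. By \eqref{est.Lip}, we may assume that $u_k\to u_0$ uniformly in $B_{3/2}$, $\hA_k\to a$, and $n_k\to n$. Use coordinates in which $n=-e_d$, and let $B_1^+=B_1\cap\{x_d>0\}$.

By \eqref{hyp.flat} and Theorem \ref{thm.Lip}, $\one_{\{u_k\ne0\}}\to\one_{B_1^+}$ in $L^1(B_1)$. So $u_0=0$ in $B_1\setminus B_1^+$, and the second term of $J_{\e_k}(u_k;B_1)$ tends to $|B_1^+|$. Apply \eqref{est.lower} with $w=u_k$, and then Corollary \ref{cor.comp}. We obtain
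\begin{equation}\label{est.u0}
\int_{B_1}|\nabla u_0|_a^2+|B_1^+|\le\int_{B_1}\big(|\nabla v|_a^2+\one_{\{v\ne0\}}\big)
\end{equation}
for every Lipschitz $v$ with $v=u_0$ on $\partial B_1$.

Perturbations supported in $B_1^+$ show that $\nabla\cdot(a\nabla u_0)=0$ there. Hence $u_0$ is smooth up to $B_1\cap\{x_d=0\}$. Next take $v(x)=u_0(x-t\eta(x)e_d)$ with $\eta\in C_0^\infty(B_{1/2})$. The set $\{v\neq0\}$ lies in $\{x_d>t\eta(x)\}$. Differentiating in \eqref{est.u0} at $t=0$, we get
\begin{equation*}
\int_{\{x_d=0\}}\eta\,\big(|\nabla u_0|_a^2-1\big)\,dx'=0 .
\end{equation*}
So $q=\partial_du_0(0)$ satisfies $|q\otimes e_d|_a=1$, and $|u_0-q\,x_d^+|\le C|x|^2$ near $0$. Fix a small $r$, and normalize $q$ with respect to $\hA_k$. The conclusion then holds for large $k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
By \eqref{est.Lip}, $u$ is $K$-Lipschitz in $B_{3/2}$ with $K=C(1+M)$. Let $\tau$ be small depending on $K$, and let $\delta$, $r_*=r$ and $U_0=U$ be given by Lemma \ref{lem.initial}. Put $r_0=\tau\sqrt\delta$, and fix $y\in\partial D\cap B_{r_0}$. The function
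\begin{equation*}
\tilde u(x)=\frac2{r_*}\,u\Big(y+\frac{r_*}2x\Big)
\end{equation*}
belongs to $\cM_{\tilde\e}$, for translated coefficients and $\tilde\e=2\e/r_*\le2\tau$. From now on $H$ and $\cE$ refer to $\tilde u$. We have $H(1;U_0)\le C\tau$, and $\cE(1;U_0)\le C\tau^\gamma$ by \eqref{est.start}.

We apply Lemma \ref{lem.decay} at the radii $\theta^j$ to construct $U_1,U_2,\dots$. Put
\begin{equation*}
E_j=\cE(\theta^j;U_j)^+,\qquad s_j=(\tilde\e/\theta^j)^{\gamma/2}.
\end{equation*}
Each application gives
\begin{equation*}
E_{j+1}\le\theta(E_j+s_j),\qquad H(\theta^{j+1};U_{j+1})\le C(E_j+s_j)^{\beta/2}.
\end{equation*}
Since $s_j$ is increasing and $2\theta\le1$, induction yields $E_j\le\theta^jE_0+s_j$. Thus there is a fixed $c_0>0$ such that, if $\tau$ is small, the hypothesis of Lemma \ref{lem.decay} holds at every step with $\tilde\e/\theta^j\le c_0$. We conclude that
\begin{equation*}
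\inf_{U\in\cH}H(r;U)\le C\big(r^\alpha+(\tilde\e/r)^\alpha\big),\qquad\alpha=\beta\gamma/4,
\end{equation*}
for $\tilde\e/c_0\le r\le1$. For $r<\tilde\e/c_0$ this is trivial, since $H\le C$. Scaling back and using $r_*\ge\sqrt\delta$, we obtain \eqref{est.main} for all $r\le2r_0$.

It remains to locate $D$. Let $r\in(\e,r_0)$. Applying the last estimate at radius $2r$, we find $U=q(x\cdot\nu)^+$ with
\begin{equation*}
|u-U(\cdot-y)|\le\kappa r\ \text{ in }B_{2r}(y),\qquad\kappa=C\big(r^\alpha+(\e/r)^\alpha\big).
\end{equation*}
Let $x\in B_r(y)$, and let $C_2$ be large. If $(x-y)\cdot\nu>C_2\kappa r$, then $u(x)\ne0$, so $x\in D$. If $(x-y)\cdot\nu\le-C_2\kappa r$, then $C_2\kappa<1$ and $|u|\le\kappa r$ in $B_{C_2\kappa r}(x)$. By \eqref{est.nondeg}, $x\notin\supp u$. These are the inclusions of Definition \ref{def.flat}, with $n=-\nu$.
\end{proof}

\section{Constant Coefficients}

In this section we prove Theorem \ref{thm.const}. Now $J_\e=J_0$ for every $\e>0$, and $\hA=A$.

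\subsection{H\"older continuity of the normal}
Translate a flat point to the origin. By Theorem \ref{thm.Lip}, a suitable rescaling of $u$ satisfies the hypotheses of Theorem \ref{thm.main} for every $\e\le\delta$. We may therefore take $\e$ as small as we please at each radius. For all $y\in\partial D\cap B_{r_0}$ and $r<r_0$, we obtain $U_{y,r}\in\cH$ with
\begin{equation*}
\sup_{B_r(y)}|u-U_{y,r}(\cdot-y)|\le Cr^{1+\alpha}.
\end{equation*}

On $\cH$, the distance $|U-U'|$ is comparable to $\sup_{B_1}|U(x)-U'(x)|$. Comparing consecutive dyadic radii, we see that $U_{y,r}$ converges, as $r\to0$, to some $U_y=q_y(x\cdot\nu_y)^+$, and
\begin{equation}\label{est.expansion}
|u(x)-U_y(x-y)|\le C|x-y|^{1+\alpha}.
\end{equation}
As at the end of Section 4, it follows that a point $x$ near $y$ lies in $D$ if $(x-y)\cdot\nu_y>C|x-y|^{1+\alpha}$, and lies outside $\overline D$ if $(x-y)\cdot\nu_y<-C|x-y|^{1+\alpha}$. Comparing \eqref{est.expansion} at two free boundary points gives $|U_y-U_{y'}|\le C|y-y'|^\alpha$.

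Hence, near $0$, $D$ is the region on one side of a $C^{1,\alpha}$ graph. By the boundary Schauder estimate for systems \cite{GM12}, $u$ is $C^{1,\alpha}$ up to this graph, and $\nabla u(0)=q_0\otimes\nu_0$.

\subsection{Analyticity}
We use the partial hodograph transform, as in \cite{KNS78}. Choose coordinates in which $q_0=\be$ and $\nu_0=e_d$, and let $a$ be the transformed tensor. The map $y=(x',u^1(x))$ is a $C^{1,\alpha}$ diffeomorphism from a neighborhood of $0$ in $\overline D$ onto a neighborhood of $0$ in $\{y_d\ge0\}$. Write
\begin{equation*}
x_d=y_d+\varphi(y),\qquad u(x)=y_d\,\be+w(y).
\end{equation*}
Then $w^1\equiv0$, $w=0$ on $\{y_d=0\}$, and $\nabla\varphi(0)=0$, $\nabla w(0)=0$. In the variables $y$, the excess $\int_D|\nabla u-\be\otimes e_d|_a^2$ becomes $\int_{\{y_d>0\}}W(\nabla\varphi,\nabla w)\,dy$, where
\begin{equation*}
W(\nabla\varphi,\nabla w)=(1+\partial_d\varphi)\,\bigg|\nabla w-\frac{(\be+\partial_dw)\otimes\nabla\varphi}{1+\partial_d\varphi}\bigg|_a^2 .
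\end{equation*}

Consider small smooth perturbations of $(\varphi,w)$ that are supported near $0$, preserve $w^1\equiv0$, and preserve $w=0$ on $\{y_d=0\}$. They correspond to admissible competitors for $u$. By \eqref{eq.calib}, $(\varphi,w)$ is therefore a critical point of $\int W$, with the natural boundary condition for $\varphi$ and the Dirichlet condition for $w$.

The function $W$ is analytic near the origin, and its quadratic part $|\nabla w-\be\otimes\nabla\varphi|_a^2$ is positive definite. So, near $0$, the Euler--Lagrange system is strongly elliptic, and the boundary conditions are coercive and hence complementing. Tangential difference quotients and the Schauder estimates \cite{ADN64} show that $(\varphi,w)$ is smooth up to $\{y_d=0\}$. By Morrey's theorem on analytic elliptic systems with complementing boundary conditions \cite[Chapter 6]{Mo66}, it is analytic there. The free boundary is the graph $x_d=\varphi(x',0)$, so it is analytic, and $u$ is analytic up to it.

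Finally, points of the reduced boundary are flat, by De Giorgi's blow-up theorem. This completes the proof of Theorem \ref{thm.const}. \qed

\end{document}
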